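# Non-Equilibrium Steady States for the Nonlinear Schrödinger Equation with an Inertial Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** In wave turbulence, forcing and damping are separated by an inertial range in which nothing is dissipated. We study the cubic Schrödinger equation on a torus, of either sign, with white noise on finitely many Fourier modes and a viscous or hyperviscous damping that vanishes on an arbitrary finite set of modes. A steady state exists as soon as two modes are forced. If the differences of the forced modes generate the lattice, it is unique and attracts every solution. No parameter has to be small, and the lowest modes need not be damped. The proof rests on a large-amplitude analysis of the dissipation and on controllability.

## 1. Introduction

The purpose of this paper is to carry the method of Cuneo, Eckmann, Hairer and Rey-Bellet [CEHR] from networks of oscillators over to the basic model of wave turbulence [ZLF]. We consider the cubic Schrödinger equation, driven by white noise on a few Fourier modes. The damping is switched off on a finite set of modes, the *inertial range*, which may contain all the forced ones. We show that this system has a steady state, that the state is unique under a condition on the forced modes, and that all solutions then converge to it in law.

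When every mode is damped, the mass $\|u\|_{L^2}^2$ is a Lyapunov function, and steady states are well studied [KS, DO]. With an inertial range, the mass stays bounded only if the nonlinearity carries it to the damped modes as fast as it is injected. Hani, Li, Nahmod and Staffilani [HLNS] proposed the construction of such steady states as an approach to cascades. They left the full equation open and treated a three-mode resonant reduction. For finite-dimensional systems of fluid type with partial damping, existence was proved in [BL] under conditions on the dynamics near the undamped subspace, and in [BBCL] for generic nonlinearities when fewer than two thirds of the modes are undamped. We know of no earlier existence result for the full Schrödinger equation with an inertial range.

The idea we take from [CEHR], which builds on [RT], is the following. One starts at very high energy and supposes that the dissipation integral is small. The fast motion must then be invisible to the damping, and a rigidity argument, in which no cancellation is possible at an extreme site, shows that there is no such motion. Different regions of phase space require different time scales.

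Two things are new here. First, rigidity leaves exceptions: a plane wave in the inertial range is never damped, however large its amplitude $R$. The time scale $R^{-2}$ of the nonlinearity only forces the solution to be near such a wave. We then pass to the time scale $R^{-1}$ of sound waves, and show that the noise excites these too strongly for the solution to stay there. Using noise to leave an undamped invariant set is in the spirit of [BL]. Second, the moment bounds we obtain are too weak to give moments of the linearized flow, as used in [HM]. We therefore use a coupling that needs only a logarithmic moment.

Informally, our assumptions are these:

- **C1:** Only finitely many modes are undamped, and the damping is strong enough at high frequency.
- **C2:** The noise is not confined to a single undamped mode.
- **C3:** The forced modes generate all others through the nonlinearity.

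C1 and C2 give existence, and C3 gives uniqueness and convergence.

Section 2 makes these conditions precise and states the main result. Section 3 deduces it from a controllability property and a Lyapunov condition. These are verified in Sections 4 and 5. The core of the paper is Section 5, which can be read directly after Section 2.

All parameters are fixed throughout. We obtain neither a rate of convergence nor any information on the Kolmogorov–Zakharov spectrum.

## 2. Setup and results

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized Lebesgue measure. We write $e_k$ for the Fourier basis, $f_k$ for the Fourier coefficients of $f$, $\|f\|_p$ for the $L^p$ norm, and $\|f\|=\|f\|_2$. The phase space is $\mathcal H=L^2(\mathbb T^d,\mathbb C)$, with the real scalar product $\langle f,h\rangle=\operatorname{Re}\int f\bar h$. The equation is
$$
du=\big(Lu+\mathcal N(u)\big)\,dt+dW,\qquad L=i\Delta-D,\qquad \mathcal N(u)=-i\lambda|u|^2u. \tag{2.1}
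$$
Here $\lambda\in\mathbb R\setminus\{0\}$, $De_k=\gamma_ke_k$ with $\gamma_k\ge0$, and
$$
W(t)=\sum_{k\in\mathcal Z}b_k\beta_k(t)e_k .
$$
The set $\mathcal Z\subset\mathbb Z^d$ is finite, $b_k>0$ on $\mathcal Z$, and the $\beta_k$ are independent complex Brownian motions with $d\beta_k\,d\bar\beta_k=dt$ and $d\beta_k\,d\beta_k=0$. We put $b_k=0$ off $\mathcal Z$, and $B=\sum b_k^2$.

We denote by $\mathbf P_x$ and $\mathbf E_x$ the law and expectation for $u(0)=x\in\mathcal H$, and by $P_t$ the transition semigroup. Constants $c,C>0$ may change from line to line, and never depend on $x$.

### 2.1 Damping and forcing

**Condition C1.** There is $s\ge d/2$ such that $c|k|^{2s}\le\gamma_k\le C|k|^{2s}$ for all but finitely many $k$.

The inertial range $\mathcal K=\{k:\gamma_k=0\}$ is then finite. We assume that it is not empty.

**Condition C2.** For every $k\in\mathcal K$ there is $l\in\mathcal Z$ with $l\neq k$.

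**Condition C3.** The set $\mathcal Z-\mathcal Z$ generates the group $\mathbb Z^d$.

C2 holds whenever $|\mathcal Z|\ge2$, so it follows from C3.

**Example.** Take $\gamma_k=\nu|k|^{2s}\mathbf 1_{|k|>K_+}+\nu'\mathbf 1_{|k|<K_-}$ with $\nu>0$ and $\nu'\ge0$. Let $\mathcal Z$ consist of one mode and its translates by the $d$ unit coordinate vectors. Then C1–C3 hold if $s\ge d/2$. This covers ordinary viscosity for $d\le2$, and hyperviscosity with $s\ge3/2$ for $d=3$.

We shall write
$$
U=\sum_{k\in\mathcal K}u_ke_k,\qquad v=u-U,\qquad M=\|u\|^2,\qquad r=(1+M)^{1/2},\qquad g=\langle u,Du\rangle .
$$
By C1, Sobolev embedding and interpolation,
$$
g\asymp\|v\|_{H^s}^2,\qquad \|f\|_4^4\le C\|f\|^2\|f\|_{H^s}^2,\qquad \|f\|_6^6\le C\|f\|^2\|f\|_{H^s}^4. \tag{2.2}
$$

### 2.2 Solutions

Let $E$ be the space of continuous paths $\omega:[0,1]\to\mathbb C^{\mathcal Z}$ starting at $0$. Let $\mathbb W$ be the law of $(\beta_k)$ on $E$, and $E_0$ its Cameron–Martin space. We write $S(x,\omega)=u(1)$ for the solution driven by the path $\omega$.

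**Proposition 2.1.** *Assume C1.*

1. *For each $x$, almost surely, (2.1) has a unique global solution in $C_t\mathcal H\cap L^2_{t,\rm loc}H^s$. It is smooth in space for $t>0$, and*
$$
dM=(B-2g)\,dt+dN,\qquad d[N]\le2BM\,dt, \tag{2.3}
$$
*where $N$ is a martingale.*
2. *The map $S$ is defined and $C^1$ on an open subset of $\mathcal H\times E$ containing $\mathcal H\times E_0$, and $D_xS$ is compact.*
3. *We have $\sup_{t\le1}r(u(t))\le r(x)+Y$, where $Y\ge0$ has exponential moments of all orders, uniformly in $x$. For each $R$, the measures $P_1(x,\cdot)$ with $\|x\|\le R$ form a tight family.*
4. *Let $Z(x,\omega)=1+C\int_0^1\|u\|_4^4\,dt$, with $C$ large enough. If $\|y\|e^{Z}\le1$, the solution started at $x+y$ stays within $e^Z\|y\|$ of $u$ up to time $1$. Moreover, $\mathbf E_xZ\le C(1+\|x\|^4)$.*

*Proof.* Suppose that $\dot w=Lw+f$ on a time interval of length at most $1$. The energy identity and (2.2) bound $w$ in $C_t\mathcal H\cap L^2_tH^s\subset L^4_{t,x}$ by $C(\|w(0)\|+\|f\|_{L^{4/3}_{t,x}})$. The equation for $w=u-W$ is therefore locally solvable by contraction in $L^4_{t,x}$, and the solution continues as long as this norm is finite. The linearized equation is solved in the same way, on finitely many intervals where $\|u\|_{L^4_{t,x}}$ is small. By the implicit function theorem, $S$ is $C^1$ on an open set.

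The energy estimate in $H^s$ reads
$$
\tfrac{d}{dt}\|w\|_{H^s}^2+c\|w\|_{H^{2s}}^2\le C\big(\|w\|_{H^s}^2+\|u\|_6^6+\|W\|^2\big).
$$
We start it at a time when $u\in H^s$, and use (2.2) and Gronwall's lemma. This bounds $\|u(t)\|_{H^s}$, for $t>0$, in terms of $\sup\|u\|$, $\int\|u\|_{H^s}^2$ and $\sup\|W\|$. It also shows that $\|u\|_\infty^2$ is locally integrable in $t>0$. Smoothness follows by iteration from $\|\mathcal N(u)\|_{H^\ell}\le C_\ell\|u\|_\infty^2\|u\|_{H^\ell}$. The linearized flow then maps $\mathcal H$ boundedly into $H^s$, so $D_xS$ is compact.

Since $\langle\mathcal N(u),u\rangle=0$, Itô's formula gives (2.3). Together with (2.2), this excludes blow-up. For $\omega\in E_0$ the deterministic mass identity does the same. From (2.3) we get $dr\le\frac B2dt+dN/(2r)$, and this martingale has quadratic variation at most $Bt/2$. This gives the bound on $r$. The bound on $\mathbf E_xZ$ then follows from (2.2) and (2.3), and tightness follows from the $H^s$ estimate.

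Finally, the difference $w$ of two solutions $u+w$ and $u$ satisfies
$$
\tfrac12\tfrac d{dt}\|w\|^2+\langle w,Dw\rangle\le|\lambda|\int\big(2|u|^2|w|^2+|u||w|^3\big).
$$
While $\|w\|\le1$, (2.2) and Young's inequality bound the right side by $\frac12\langle w,Dw\rangle+(\frac12+C\|u\|_4^4)\|w\|^2$. This proves part 4. ∎

In particular, $P_t$ is a Feller semigroup on $\mathcal H$.

### 2.3 Main result

We set
$$
a=3^{-|\mathcal K|},\qquad \alpha=a/5 .
$$

**Theorem 2.2.** *Assume C1.*

1. *Under C2, for each $\theta\in(0,\alpha)$ there is $C$ such that, for all $x\in\mathcal H$ and $t\ge0$,*
$$
\mathbf E_x\,e^{\|u(t)\|^\theta}\le C+C(1+t)^{-2}e^{\|x\|^\alpha}. \tag{2.4}
$$
*Equation (2.1) has an invariant probability measure. Every such measure $\mu$ is carried by smooth functions and satisfies $\int e^{\|u\|^\theta}d\mu\le C$.*
2. *Under C3, the invariant probability measure $\mu$ is unique and has full support. For every $x\in\mathcal H$, $P_t(x,\cdot)$ converges weakly to $\mu$ as $t\to\infty$.*

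**Remark 2.3.** C2 is necessary for (2.4). If it fails for $k\in\mathcal K$, the line $\mathbb Ce_k$ is invariant, and on it $\mathbf E_xM(t)=\|x\|^2+b_k^2t$.

**Remark 2.4.** The steady state carries a cascade. For $\mathcal S\subset\mathcal K$, the flux of mass out of $\mathcal S$ is $\Pi_{\mathcal S}(u)=-2\sum_{k\in\mathcal S}\operatorname{Re}(\mathcal N(u)_k\bar u_k)$. It is bounded by $C\|u\|_4^4$, hence is $\mu$-integrable. Itô's formula and stationarity give
$$
\int\Pi_{\mathcal S}\,d\mu=\sum_{k\in\mathcal S}b_k^2 .
$$
Suppose for instance that $\mathcal K=\{|k|\le K_+\}$ and $\mathcal Z\subset\{|k|\le K_f\}$. Then the mean flux through every sphere of radius between $K_f$ and $K_+$ equals $B$. In particular, mass does not accumulate indefinitely in the lowest modes, even though they are undamped.

## 3. A general result about the transition semigroup

In this section we use only Proposition 2.1 and the two conditions below. Put $V_\theta=\exp(r^\theta)$.

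**Condition H1.** For every $x\in\mathcal H$:

(a) for $\mathbb W$-almost every $\omega$, the operator $D_\omega S(x,\omega):E_0\to\mathcal H$ has dense range;

(b) $P_1(x,\mathcal U)>0$ for every non-empty open set $\mathcal U$.

**Condition H2.** For every $\theta\in(0,\alpha)$, we have $P_1V_\theta\le(1-r^{-2})V_\theta$ outside a bounded set.

Section 4 shows that C1 and C3 imply H1. Section 5 shows that C1 and C2 imply H2. Theorem 2.2 thus follows from the next statement.

**Theorem 3.1.** *Under H2, the conclusions of Theorem 2.2(1) hold. Under H1 and H2, so do those of Theorem 2.2(2).*

The two parts are proved in §3.1 and §3.3.

### 3.1 Moment bounds and existence

Fix $\theta<\theta'<\alpha$, and write $V=V_\theta$ and $V'=V_{\theta'}$. By Proposition 2.1(3), $P_tV\le CV$ and $P_tV'\le CV'$ for $t\le1$. Let $\mathcal B$ be a ball outside which H2 holds for both functions. Set
$$
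\tau=\min\{j\ge1:u(j)\in\mathcal B\},\qquad p_j(x)=\mathbf E_x[V(u(j));\tau>j].
$$
For $j\ge1$, H2 gives
$$
p_j-p_{j+1}\ge\mathbf E_x[(r^{-2}V)(u(j));\tau>j],\qquad \mathbf E_x[V'(u(j));\tau>j]\le CV'(x).
$$
Since $V=(r^{-2}V)^{2/3}(r^4V)^{1/3}$ and $r^4V\le CV'$, Hölder's inequality yields $p_j^3\le C(p_j-p_{j+1})^2V'(x)$. Hence $p_{j+1}^{-1/2}-p_j^{-1/2}\ge cV'(x)^{-1/2}$, and so $p_j\le CV'(x)j^{-2}$.

Decomposing according to the last visit to $\mathcal B$, we find
$$
P_nV(x)\le p_n(x)+\sup_{\mathcal B}V+\sum_{j\ge1}\sup_{\mathcal B}p_j\le Cn^{-2}V'(x)+C .
$$
This proves (2.4).

By (2.2)–(2.4), $t^{-1}\int_0^t\mathbf E_0\|u\|_{H^s}^2$ is bounded for $t\ge1$. The Krylov–Bogolyubov argument therefore provides an invariant measure. If $\mu$ is invariant, even only under $P_1$, then for each $\ell>0$,
$$
\int\min(V,\ell)\,d\mu\le\int\min(\ell,\,C+Cn^{-2}V')\,d\mu .
$$
Letting $n\to\infty$ and then $\ell\to\infty$ gives $\int V\,d\mu\le C$. Invariant measures are carried by smooth functions by Proposition 2.1(1).

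### 3.2 Asymptotic coupling

Assume H1 and H2. Let $\mu$ be an ergodic invariant measure for $P_1$. Fix $f:\mathcal H\to[0,1]$ with Lipschitz constant at most $1$. The following argument adapts the use of approximate right inverses in [HM, KNS].

**Proposition 3.2.** *There is a point $z\in\mathcal H$ at which the family $(P_nf)_{n\ge0}$ is equicontinuous.*

*Proof.* The function $Z$ of Proposition 2.1(4) is integrable for $\mu\otimes\mathbb W$. By H1(a) and inner regularity, there is a compact set $\mathcal Q\subset\mathcal H\times E$ on which $D_\omega S$ has dense range, and such that $\int_{\mathcal Q^c}(1+Z)\,d(\mu\otimes\mathbb W)\le\frac12$. Put $\ell=-1$ on $\mathcal Q$ and $\ell=Z$ elsewhere. The mean of $\ell$ is at most $-\frac12$.

*One step.* Since $D_xS$ is compact, at each point of $\mathcal Q$ there is a bounded linear map $T:\mathcal H\to E_0$ with $\|D_xS+D_\omega S\,T\|<e^{-1}$. Since $S$ is $C^1$ and $\mathcal Q$ is compact, we obtain finitely many open sets $\mathcal U_i$ covering $\mathcal Q$, maps $T_i$, and $\eta_0\in(0,1]$ such that
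$$
\|S(x+w,\omega+T_iw)-S(x,\omega)\|\le e^{-1}\|w\|\qquad\text{for }(x,\omega)\in\mathcal U_i,\ \|w\|\le\eta_0 .
$$
Choose Lipschitz functions $\chi_i\ge0$, vanishing outside $\mathcal U_i$, whose sum is at most $1$ and equals $1$ on $\mathcal Q$. Set $\chi_0=1-\sum_{i\ge1}\chi_i$ and $T_0=0$.

Given $x$ and $w$, draw $\omega$ from $\mathbb W$, then draw $i$ with probability $\chi_i(x,\omega)$, and put $\omega'=\omega+T_iw$. If $\|w\|e^{Z(x,\omega)}\le\eta_0$, then
$$
\|S(x+w,\omega')-S(x,\omega)\|\le e^{\ell(x,\omega)}\|w\|. \tag{3.1}
$$

The law of $\omega'$ is absolutely continuous with respect to $\mathbb W$, and within $C\|w\|$ of it in total variation. Indeed, for $|F|\le1$,
$$
\mathbf EF(\omega')=\sum_i\int\chi_i(x,\omega)F(\omega+T_iw)\,d\mathbb W=\sum_i\int(\chi_iF)(x,\omega+T_iw)\,d\mathbb W+O(\|w\|).
$$
By the Cameron–Martin theorem, removing the shifts costs another $O(\|w\|)$.

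*Iteration.* Let $\ell_j$ and $Z_j$ be the values of $\ell$ and $Z$ at the $j$-th step of the chain $u(j)$. By Birkhoff's theorem, we can choose its starting point $z$ so that almost surely
$$
\Xi=\sup_n\Big(\frac n4+Z_n+\sum_{j<n}\ell_j\Big)<\infty .
$$
Given $\varepsilon>0$, fix $\Xi_0$ with $\mathbf P_z(\Xi>\Xi_0)\le\varepsilon$. Start a second chain at $z+w_0$, where $\eta=e^{\Xi_0}\|w_0\|\le\eta_0$. Drive it by $\omega_j'$ as above for as long as the difference of the chains satisfies $\|w_j\|\le\eta e^{-j/4}$, and by $\omega_j$ afterwards.

On $\{\Xi\le\Xi_0\}$, induction with (3.1) gives $\|w_j\|e^{Z_j}\le\eta e^{-j/4}$ for all $j$. Given the past, the law of the $j$-th noise of the second chain is always within $C\eta e^{-j/4}$ of $\mathbb W$. Its whole noise sequence is therefore within $C\eta$ of $\mathbb W^{\otimes\mathbb N}$ in total variation. Hence $|P_nf(z+w_0)-P_nf(z)|\le\varepsilon+C\eta$ for all $n$. ∎

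### 3.3 Uniqueness and convergence

We conclude by a lower bound argument as in [LS]. By (2.4) and Proposition 2.1(3), there is a compact set $\mathcal C$ with $\liminf_nP_n(x,\mathcal C)\ge\frac12$ for all $x$. Let $\mathcal U$ be an open ball centred at $z$. The function $P_1(\cdot,\mathcal U)$ is lower semicontinuous, and positive by H1(b), so it has a positive minimum on $\mathcal C$. There is thus $p>0$ such that, for every $x$, $P_n(x,\mathcal U)\ge p$ for all large $n$.

Put
$$
O=\sup_{x,y}\limsup_n|P_nf(x)-P_nf(y)|,\qquad o=\sup_n\operatorname{osc}_{\mathcal U}P_nf .
$$
Two independent chains started at $x$ and $y$ are both in $\mathcal U$, at a suitable time, with probability at least $p^2$. If $O>o$, the Markov property and Fatou's lemma give $O\le O-p^2(O-o)$, which is absurd. So $O\le o$, and shrinking $\mathcal U$ gives $O=0$ by Proposition 3.2.

Integrating in $y$ against $\mu$ shows that $P_n(x,\cdot)\to\mu$ weakly. Hence $\mu$ is the only invariant measure of $P_1$, and it coincides with the invariant measure of §3.1. It has full support by H1(b).

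Finally, the family $(P_tf)_{t\le1}$ is equicontinuous at each point, by Proposition 2.1(4). Weak convergence is uniform over bounded equicontinuous families of test functions [R], so the convergence also holds in continuous time. This proves Theorem 3.1. ∎

## 4. Hypoellipticity

This section adapts known techniques, from [MP, HM] for part (a) of H1 and from [S, GHM] for part (b).

**Proposition 4.1.** *Conditions C1 and C3 imply H1.*

Both parts use the following form of C3: a set of modes that contains $\mathcal Z$ and is stable under $k\mapsto k+l-l'$, for all $l,l'\in\mathcal Z$, is all of $\mathbb Z^d$. Let $\mathcal H_0$ be the complex span of $\{e_k:k\in\mathcal Z\}$.

*Proof of (a).* Almost every $\omega$ has the Brownian quadratic covariations along dyadic partitions. Fix such a path. Suppose that $p(t,\omega(t))$ vanishes on $(0,1)$, where $p$ is a polynomial in the real coordinates of $\omega$ with coefficients that are $C^1$ in $t$. Taking its covariation with the $j$-th coordinate shows that $\partial_jp(t,\omega(t))$ vanishes too. By induction, all coefficients of $p$ vanish. This argument is pathwise, so the coefficients need not be adapted.

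Let $J_{t,1}$ be the linearized flow, let $\phi_1$ be orthogonal to the range of $D_\omega S$, and put $\phi(t)=J_{t,1}^*\phi_1$. Then $\phi_k\equiv0$ for $k\in\mathcal Z$. On $(0,1)$, both $\phi$ and $u-W$ are $C^1$ in time with values in smooth functions.

Suppose that $\phi_k\equiv0$, and let $\zeta\in\mathbb Ce_k$. Differentiating $\langle\phi,\zeta\rangle=0$ gives
$$
\big\langle\phi,\;i(2|u|^2\zeta+u^2\bar\zeta)\big\rangle=0 .
$$
Writing $u=(u-W)+W$ makes this a polynomial of the above kind. Its quadratic part must vanish, so the same identity holds with $u$ replaced by any $\eta\in\mathcal H_0$. Adding the identities for $\eta$ and $i\eta$ gives $\langle\phi,i|\eta|^2\zeta\rangle=0$. By polarization, $\phi_{k+l-l'}\equiv0$ for $l,l'\in\mathcal Z$. Hence $\phi\equiv0$, and $\phi_1=0$. ∎

*Proof of (b).* Fix $\ell>d/2$. Call a trigonometric polynomial $\zeta$ *available* if every smooth $x$ can be steered arbitrarily close to $x+\zeta$ in $H^\ell$, in arbitrarily short time, by a piecewise linear path $\omega$. Controlled flows are continuous in $H^\ell$, so sums of available elements are available. Each $\zeta\in\mathcal H_0$ is available: take $\dot W=\zeta/\delta$ during a time $\delta\to0$.

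Suppose that all real multiples of $\zeta$ are available. Translate $x$ by $\delta^{-1/3}\zeta$, run the unforced equation for a time $\delta$, and translate back. While $w=u-\delta^{-1/3}\zeta$ is bounded in $H^\ell$, it satisfies
$$
\dot w=Lw+\delta^{-1}\mathcal N(\zeta)+O(\delta^{-2/3})\quad\text{in }H^\ell .
$$
By Duhamel's formula, $w$ does stay bounded, and $w(\delta)\to x+\mathcal N(\zeta)$. So $\mathcal N(\zeta)$ is available.

Since $\mathcal N(c\zeta)=|c|^2c\,\mathcal N(\zeta)$, if a complex subspace $\mathcal V$ is available, then so is the complex span of $\mathcal N(\mathcal V)$. By polarization, this span contains $e_{k+l-l'}$ whenever $e_k,e_l,e_{l'}\in\mathcal V$. Hence all trigonometric polynomials are available.

Now choose a trigonometric polynomial in $\mathcal U$. There are an $H^\ell$-ball around it and $t_0>0$ such that unforced solutions starting in the ball stay in $\mathcal U$ for a time $t_0$. Starting from $x$, first wait briefly, so that the solution becomes smooth. Then steer it into the ball before time $1$, wait for a time $t_0$ or until time $1$, and repeat. After finitely many rounds we have a path $\omega\in E_0$ with $S(x,\omega)\in\mathcal U$. Since $S$ is continuous there and $\mathbb W$ has full support, $P_1(x,\mathcal U)>0$. ∎

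## 5. Lyapunov condition

We assume C1 and C2 throughout this section.

**Theorem 5.1.** *Condition H2 holds.*

As in [CEHR], everything depends on a lower bound for the dissipation integral
$$
\Gamma(t)=\int_0^tg\,dt' .
$$
Let $R=\|x\|$ be large, and set
$$
A=R^\alpha,\qquad \sigma=\min\Big(1,\ \inf\big\{t:\Gamma(t)\ge A\ \text{ or }\ |M(t)-R^2|\ge AR\big\}\Big).
$$
On $[0,\sigma]$ we have $R^2/2\le M\le2R^2$ and $\Gamma\le A$.

**Proposition 5.2.** *For $R$ large, $\mathbf P_x(\Gamma(\sigma)=A)\ge1-CA^{-1/2}$.*

*Proof of Theorem 5.1.* Write $V_\theta=\Phi(M)$, so that $\Phi'(M)=\frac\theta2r^{\theta-2}V_\theta$. Let $\psi(r)=r^{2\theta-2}e^{r^\theta}$. By (2.3), Itô's formula and localization,
$$
P_1V_\theta(x)+2\,\mathbf E_x\int_0^1g\,\Phi'(M)\,dt\le V_\theta(x)+C\,\mathbf E_x\int_0^1\psi(r)\,dt .
$$
The function $\psi$ is eventually increasing, and $\psi(r+y)\le e^y\psi(r)$ for $r\ge1$, $y\ge0$. By Proposition 2.1(3), the last term is therefore at most $CR^{2\theta-2}V_\theta(x)$.

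On $[0,\sigma]$, the quantity $r^\theta$ varies by $O(R^{\theta+\alpha-1})=O(1)$, so $\Phi'(M)\ge cR^{\theta-2}V_\theta(x)$. Proposition 5.2 now gives
$$
P_1V_\theta(x)\le\big(1-cR^{\alpha+\theta-2}+CR^{2\theta-2}\big)V_\theta(x).
$$
Since $\theta<\alpha$, this implies H2. ∎

It remains to prove Proposition 5.2. We shall show that $\sigma$ is small. After deriving equations for the density and the current, we show in §5.2 that the solution is near a plane wave for most of $[0,\sigma]$. In §5.3 we show that this cannot last.

### 5.1 Density and current

For each $k\in\mathcal K$, fix $l(k)\in\mathcal Z\setminus\{k\}$. Let $K=\max_{\mathcal K}|k|$, and choose $m_0\ge2K$ such that $|l(k)-k|\le m_0$ for all $k\in\mathcal K$. Put
$$
\Lambda=\{m\in\mathbb Z^d:0<|m|\le m_0\},\qquad K_0=3K+2m_0,\qquad \nu_{km}=|k+m|^2-|k|^2 .
$$
Let $\rho=|u|^2$, whose mean is $M$. For $m\in\Lambda$ we consider
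$$
\rho_m=\sum_ku_{k+m}\bar u_k,\qquad y_m=-i\sum_{|k|\le K_0}\nu_{km}u_{k+m}\bar u_k .
$$
Both are bounded by $CM$. Up to its sign and the truncation, $y_m$ is a Fourier coefficient of the divergence of the mass current.

**Lemma 5.3.** *For $m\in\Lambda$,*
$$
d\rho_m=(y_m+F_m)\,dt+dN_m,\qquad dy_m=\big(-\lambda|m|^2(\rho^2)_m+G_m\big)\,dt+dN_m', \tag{5.1}
$$
*where $|F_m|\le C(\sqrt{Mg}+g)$ and $|G_m|\le CM(1+g)$. The martingales satisfy $d[N'_m,\bar N'_m]\le CM\,dt$ and*
$$
d[N_m,\bar N_m]=\sum_k\big(b_{k+m}^2|u_k|^2+b_k^2|u_{k+m}|^2\big)\,dt. \tag{5.2}
$$

*Proof.* Since $m\ne0$, there is no Itô correction, and the drift of $u_{k+m}\bar u_k$ is
$$
-(i\nu_{km}+\gamma_{k+m}+\gamma_k)\,u_{k+m}\bar u_k-i\lambda Q_{km},\qquad Q_{km}=(\rho u)_{k+m}\bar u_k-u_{k+m}\overline{(\rho u)_k}.
$$
The statements about the martingales follow directly from the form of $W$.

*The first equation.* We have $\sum_kQ_{km}=0$. The terms containing $\nu_{km}$ with $|k|>K_0$ contribute at most $C\|v\|_{H^{1/2}}^2\le Cg$. The damping terms vanish if $k$ and $k+m$ both lie in $\mathcal K$. The finitely many terms in which exactly one of them does contribute at most $C\sqrt{Mg}$. The others contribute at most $Cg$.

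*The second equation.* The quadratic terms are finite in number and bounded by $CM$. It remains to estimate
$$
\mathcal E(u)=\sum_{|k|\le K_0}\nu_{km}Q_{km}-|m|^2(\rho^2)_m .
$$
For trigonometric polynomials $f$ and $h$,
$$
\sum_k\nu_{km}f_{k+m}\bar h_k=-i\,m\cdot(\bar h\nabla f-f\nabla\bar h)_m .
$$
Apply this to $(f,h)=(\rho u,u)$ and to $(u,\rho u)$, and subtract. We obtain
$$
\sum_k\nu_{km}Q_{km}=-i\,m\cdot(\nabla\rho^2)_m=|m|^2(\rho^2)_m .
$$
Hence $\mathcal E(u)=0$ whenever the spectrum of $u$ lies in $\{|k|\le K_0-m_0\}$.

Now $\mathcal E$ comes from a four-linear form that is bounded on $L^4$, and it only contains monomials $u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}$ with $k_1-k_2+k_3-k_4=m$. Expand $\mathcal E(U+v)$ in powers of $v$. The terms of degree $0$ and $1$ involve only modes with $|k|\le3K+m_0=K_0-m_0$, so they vanish. By (2.2), the remaining terms are bounded by
$$
C\big(M\|v\|_4^2+\|v\|_4^4\big)\le CMg. \qquad ∎
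$$

### 5.2 When the density varies

If $\rho$ is not constant, the nonlinearity creates large gradients on the time scale $R^{-2}$. The next lemma expresses this through a pressure estimate of the kind used for compressible fluids [Li].

**Lemma 5.4.** *We have $\mathbf E_x\int_0^\sigma\|\rho-M\|^2\,dt\le CAR^2$.*

*Proof.* Write $\rho=M+\rho^<+\rho^>$, where $\rho^<=\sum_{m\in\Lambda}\rho_me_m$. The spectrum of $|U|^2$ lies in $\Lambda\cup\{0\}$. Thus $\rho^>$ is a projection of $2\operatorname{Re}(\bar Uv)+|v|^2$, and (2.2) gives
$$
\|\rho^>\|^2\le CMg. \tag{5.3}
$$
Since $\rho^<$ has mean zero and is orthogonal to $\rho^>$,
$$
\int\rho^<\rho^2=\int(\rho^<)^2(\rho+M)+\int\rho^<\rho^>(\rho^<+\rho^>).
$$
Using $\rho\ge0$, $\|\rho^<\|_\infty\le CM$ and (5.3), we deduce that
$$
\int\rho^<\rho^2\ge\tfrac12M\|\rho^<\|^2-CM^2g. \tag{5.4}
$$

Consider $I=\sum_{m\in\Lambda}|m|^{-2}\operatorname{Re}(\bar\rho_my_m)$. On $[0,\sigma]$ we have $|I|\le CR^4$. By Lemma 5.3, the drift of $I$ there is
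$$
-\lambda\int\rho^<\rho^2+O\big(R^4(1+g)\big).
$$
Integrate up to $\sigma$, take expectations and divide by $\lambda$. This gives $\mathbf E_x\int_0^\sigma\!\int\rho^<\rho^2\le CAR^4$, for either sign of $\lambda$. The claim follows from (5.3) and (5.4). ∎

A trigonometric polynomial of constant modulus is a plane wave, because the product of its two extreme modes cannot be cancelled. Extreme modes are used in a similar way for the Euler equation in [EHS]. We need a quantitative version.

**Lemma 5.5.** *Let $w=\sum_{k\in\mathcal K}w_ke_k$ satisfy $\|w\|\le1$, and suppose that $|(|w|^2)_m|\le\varepsilon$ for all $m\ne0$. Then $|w_kw_l|\le C\varepsilon^a$ for all $k\ne l$.*

*Proof.* Let $n=|\mathcal K|$. We may assume that $\varepsilon$ is positive and small. Put $\delta_j=\varepsilon^{3^{-j}}$. One of the $n+1$ intervals $(\delta_{j-1},\delta_j]$, $1\le j\le n+1$, contains none of the numbers $|w_k|$. Write this interval as $(\delta^3,\delta]$, so that $\varepsilon\le\delta^3\le\varepsilon^a$. Call $k$ *large* if $|w_k|>\delta$.

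Suppose that at least two modes are large. Let $k_+$ and $k_-$ be the greatest and the least of them in lexicographic order. Then $m=k_+-k_-$ is a difference of large modes in only one way. Hence, for $\varepsilon$ small,
$$
|(|w|^2)_m|\ge\delta^2-n\delta^3>\delta^3\ge\varepsilon ,
$$
which is a contradiction. So at most one mode is large, and $|w_kw_l|\le\delta^3\le\varepsilon^a$. ∎

We apply this on $[0,\sigma]$ to $w=U/(\sqrt2R)$. Put
$$
\varepsilon(t)=R^{-2}\|\rho-M\|+R^{-1}\|v\| .
$$
Since $|(|U|^2)_m-\rho_m|\le CR\|v\|$, the hypothesis of Lemma 5.5 holds with $C\varepsilon(t)$. Every term of $y_m$ is a product of two different modes, so
$$
|y_m|\le CR^2\varepsilon(t)^a+CR\|v\|\le CR^2\varepsilon(t)^a .
$$
By Lemma 5.4, $\mathbf E_x\int_0^\sigma\varepsilon^2\,dt\le CAR^{-2}\le CR^{-1}$. Hölder's inequality therefore gives
$$
\mathbf E_x\int_0^\sigma R^{-2}|y_m|\,dt\le CR^{-a/2}. \tag{5.5}
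$$

### 5.3 When the density is flat

We now rescale so as to see the sound waves on the time scale $R^{-1}$. For $m\in\Lambda$, put
$$
\xi_m=\rho_m/R,\qquad \zeta_m=y_m/R^2,\qquad \kappa_m^2=2\lambda|m|^2 ,
$$
where the square root is chosen so that $\operatorname{Re}(i\kappa_m)\ge0$. Thus $\kappa_m$ is real in the defocusing case and imaginary in the focusing case.

We have $(\rho^2)_m=2M\rho_m+((\rho-M)^2)_m$, and $|M-R^2|\le AR$ on $[0,\sigma]$. So (5.1) becomes
$$
\begin{aligned}
d\xi_m&=R\zeta_m\,dt+f_m\,dt+R^{-1}dN_m,\\
d\zeta_m&=-\kappa_m^2R\,\xi_m\,dt+f_m'\,dt+R^{-2}dN_m',
\end{aligned} \tag{5.6}
$$
with
$$
|f_m|+|f_m'|\le C\big(1+g+R^{-2}\|\rho-M\|^2+A|\xi_m|\big).
$$
Lemma 5.4 gives $\mathbf E_x\int_0^\sigma|\xi_m|\,dt\le CA^{1/2}$, and hence
$$
\mathbf E_x\int_0^\sigma\big(|f_m|+|f_m'|\big)\,dt\le CA^{3/2}. \tag{5.7}
$$

The noise acting on $\xi_m$ is of order one, while (5.5) says that $\zeta_m$ is small. We first transfer this smallness to $\xi_m$. Choose $t_0\in(0,1]$ with $\sin(\kappa_mt_0)\ne0$ for all $m\in\Lambda$, and set $h=t_0/R$.

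**Lemma 5.6.** *We have $\mathbf E_x\int_0^{(\sigma-h)_+}|\xi_m|\,dt\le CR^{-a/2}$.*

*Proof.* If $t+h\le\sigma$, Duhamel's formula for (5.6) gives
$$
\zeta_m(t+h)=\cos(\kappa_mt_0)\,\zeta_m(t)-\kappa_m\sin(\kappa_mt_0)\,\xi_m(t)+O\Big(\int_t^{t+h}\big(|f_m|+|f_m'|\big)\Big)+J(t).
$$
Here $J(t)$ is an integral over $[t,t+h]$ of bounded deterministic kernels against the martingales in (5.6), stopped at $\sigma$. Thus $\mathbf E_x|J(t)|^2\le Ch$. We solve for $\xi_m(t)$ and integrate in $t$. By (5.5) and (5.7), the expectation in the lemma is at most
$$
C\big(R^{-a/2}+hA^{3/2}+h^{1/2}\big)\le CR^{-a/2}. \qquad ∎
$$

*Proof of Proposition 5.2.* Let $X=(X_m)_{m\in\Lambda}$, where $X_m=\kappa_m\xi_m-i\zeta_m$. By (5.6),
$$
dX_m=i\kappa_mR\,X_m\,dt+(\kappa_mf_m-if_m')\,dt+\kappa_mR^{-1}dN_m-iR^{-2}dN_m' .
$$
Let $q\,dt=\sum_md[X_m,\bar X_m]$. On $[0,\sigma]$ we have $q\le C$. Keeping in (5.2) only the terms with $k\in\mathcal K$ and $m=l(k)-k$, we also find
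$$
q\ge cR^{-2}\sum_{k\in\mathcal K}b_{l(k)}^2|u_k|^2-CR^{-2}.
$$
This is where C2 is used. If $\|v\|\le R/2$, then $\|U\|^2\ge R^2/4$, and so $q\ge c$ for $R$ large.

Set $\delta=A^{-2}$, and let
$$
\mathcal T=\{t\le\sigma:\ |X(t)|>\delta/2\ \text{ or }\ \|v(t)\|>R/2\}.
$$
Note that $R^{-a/2}=A^{-5/2}$. By (5.5), Lemma 5.6 and $\Gamma(\sigma)\le A$, the Lebesgue measure of $\mathcal T$ satisfies
$$
\mathbf E_x|\mathcal T|\le h+C\delta^{-1}R^{-a/2}+CAR^{-2}\le CA^{-1/2}. \tag{5.8}
$$

Consider $\varphi(X)=1-\exp(-|X|^2/\delta^2)$. It takes values in $[0,1]$, its gradient is bounded by $C\delta^{-1}$, and its Hessian is bounded by $C\delta^{-2}$. On $\{|X|\le\delta/2\}$, the Hessian is at least $\frac12\delta^{-2}$ times the identity.

Apply Itô's formula to $\varphi(X)$ on $[0,\sigma]$. The large drift $i\kappa_mRX_m$ gives a non-negative contribution, because $\operatorname{Re}(i\kappa_m)\ge0$. Using (5.7), we obtain
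$$
1\ge c\,\delta^{-2}\,\mathbf E_x\sigma-C\delta^{-2}\,\mathbf E_x|\mathcal T|-C\delta^{-1}A^{3/2}.
$$
With (5.8), this yields
$$
\mathbf E_x\sigma\le C\big(\delta^2+A^{-1/2}+\delta A^{3/2}\big)\le CA^{-1/2}.
$$
In particular, $\mathbf P_x(\sigma=1)\le CA^{-1/2}$.

It remains to exclude an exit through the mass. If $|M(\sigma)-R^2|=AR$, then (2.3) gives $|N(\sigma)|\ge AR-2A-B\ge AR/2$. Since $\mathbf E_xN(\sigma)^2\le4BR^2$, this has probability at most $CA^{-2}$. Outside these two events we have $\Gamma(\sigma)=A$. ∎

This establishes Theorem 5.1, and with it Theorem 2.2.
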